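# The maximum of the characteristic polynomial of a complex i.i.d. matrix converges in law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Fyodorov–Hiary–Keating-type conjecture for the Ginibre ensemble and for all complex i.i.d. matrices with finite moments. The recentred maximum of the log-characteristic polynomial over the closed unit disc converges in law to a randomly shifted Gumbel variable. The shift is given by critical Gaussian multiplicative chaos. For the Ginibre ensemble we also identify the extremal process, jointly with the field.

## 1. Results

Let $A_N=N^{-1/2}(\xi_{ab})$ have i.i.d. complex entries with $\mathbb E\xi=\mathbb E\xi^2=0$, $\mathbb E|\xi|^2=1$ and all moments finite. No density is assumed. Put
$$\kappa=\mathbb E|\xi|^4-2,\qquad q(z)=(1-|z|^2)_+,\qquad U(z)=\log_+|z|-\tfrac12q(z),$$
$$\Psi_N(z)=\log|\det(A_N-z)|-NU(z),\qquad m_N=\tfrac1{\sqrt2}\big(\log N-\tfrac34\log\log N\big).$$

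**Previous results.** By analogy with Fyodorov–Hiary–Keating [FHK], Lambert [L] conjectured that $\max_{\mathbb D}\Psi_N-m_N$ converges in law, for the Ginibre ensemble and for general entries. He proved the leading order $\log N/\sqrt2$ for Ginibre on compact subdiscs. This was extended to i.i.d. entries by Cipolloni–Landon [CL1] and to Coulomb gases by Lambert–Leblé–Zeitouni [LLZ].

Subcritical chaos limits were obtained in [BDHK, CL2], and the critical limit by Cai–Fang–Guo [CFG]. To our knowledge, neither the $\log\log N$ term nor tightness was known, even for Ginibre. The analogous convergence in law is known for the circular $\beta$-ensembles [CMN, PZ, LNPZ].

**New results.** Let $X_\kappa$ be the centred Gaussian field on $\mathbb D$ with covariance $-\log|z-w|+\frac\kappa2q(z)q(w)$. Its critical chaos is
$$M_\kappa=\lim_{\epsilon\to0}\sqrt{\log(1/\epsilon)}\;e^{2X_\kappa*\rho_\epsilon-2\operatorname{Var}(X_\kappa*\rho_\epsilon)}\,d^2z,$$
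where $\rho_\epsilon=\epsilon^{-2}\rho(\cdot/\epsilon)$ is a smooth mollifier.

**Theorem 1.** There is an absolute constant $C_*\in(0,\infty)$ such that, for every entry law as above and every continuous $f:\overline{\mathbb D}\to\mathbb R$,
$$\lim_{N\to\infty}\mathbb P\big(\Psi_N\le m_N+f\text{ on }\overline{\mathbb D}\big)=\mathbb E\exp\Big(-C_*\int_{\mathbb D}e^{-2\sqrt2f}\,e^{(1-1/\sqrt2)\kappa q^2}dM_\kappa\Big).$$
The mass $Z_\kappa=\int_{\mathbb D}e^{(1-1/\sqrt2)\kappa q^2}dM_\kappa$ lies in $(0,\infty)$ almost surely. In particular, with $\mathsf G$ an independent standard Gumbel variable,
$$\max_{\overline{\mathbb D}}\Psi_N-m_N\ \Rightarrow\ \frac{\mathsf G+\log(C_*Z_\kappa)}{2\sqrt2}.$$

**Theorem 2.** Let $A_N$ be Ginibre and fix $a\in(0,\frac12)$. Consider the points $(z,\Psi_N(z)-m_N)$ for which $z\in\mathbb D$ maximises $\Psi_N$ on $D(z,N^{-a})$, with ties broken lexicographically. Jointly with the convergence $\sqrt2(\Psi_N-\frac14)\Rightarrow X_0$, this point process converges vaguely in law on $\mathbb D\times(-\infty,\infty]$. Given $X_0$, the limit is Poisson with intensity $C_*M_0(dz)\,2\sqrt2e^{-2\sqrt2x}dx$.

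The constant $C_*$ is obtained as a limit and is not evaluated.

**Inputs.** Apart from classical facts, we use the following.

* **(I1)** [RV, W] For Ginibre and smooth $\phi$ of polynomial growth, the centred statistic $\sum\phi(\lambda_i)$ is asymptotically Gaussian with variance $\frac1{4\pi}\int_{\mathbb D}|\nabla\phi|^2+\frac12\|\phi\|^2_{H^{1/2}(\partial\mathbb D)}$. Also $\sqrt2(\Psi_N-\frac14)\Rightarrow X_0$ in $H^{-3}_{\rm loc}(\mathbb D)$.
* **(I2)** [DRSV, JSW] The limit $M_\kappa$ exists vaguely in probability, does not depend on $\rho$, and is almost surely nonzero and non-atomic.
* **(I3)** Let $A$ have independent centred entries of variance $1/N$, with uniform bounds on each moment of $\sqrt NA_{ab}$. Let $G(z,\eta)$ be the resolvent at $i\eta$ of the Hermitisation of $A-z$. Fix $\epsilon,K>0$. With probability $1-O(N^{-K})$, all entries of $G$ are at most $N^{3\epsilon}$ for $|z|^2\le1+N^{-1/2}$ and $\eta\asymp N^{-1-\epsilon}$.

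Statement (I3) follows from the local laws [AEK1, Thm 5.2] and [AEK2, Thm 5.2]. At the height $\eta_0$ equal to $N^\epsilon$ times the local spacing, they give $|G_{ij}|\le C$ and $\eta_0\operatorname{Im}G_{ii}\le CN^{-1+4\epsilon/3}$. One then integrates $|\partial_\eta G_{ij}|\le\max_i\operatorname{Im}G_{ii}/\eta$ downwards, using that $\eta\operatorname{Im}G_{ii}$ is increasing.

**Method.** There are two main ingredients.

The first is a Markov property (Lemma 2.2) extending Kostlan's theorem [K]. If the angles are forgotten in one annulus, the Ginibre ensemble splits into a smaller Ginibre ensemble and an independent exterior. This allows a barrier analysis in the tradition of [B, A, BDZ, BL].

The second is a comparison identity (Proposition 7.1) that requires only two matching moments. The fourth cumulant acts through a random dilation and a tilt by one trace, and both can be undone.

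## 2. The Ginibre ensemble seen from one point

Sections 2–6 concern the Ginibre ensemble. Let $\mathrm{Gin}_n$ be the spectrum of an $n\times n$ matrix of standard complex Gaussians, which fills $D(0,\sqrt n)$. Put
$$h_n(z)=\sqrt2\big(\Psi_n(z/\sqrt n)-\tfrac14\big),\qquad h=h_N,\qquad t=\tfrac12\log N,\qquad m_t=2t-\tfrac34\log t.$$
Let $h(z;s)$ be the mean of $h$ on the circle of radius $e^s$ about $z$, with $h(z;-\infty)=h(z)$. For circles inside $D(0,\sqrt N)$,
$$h(z;s)=\sqrt2\sum_\lambda\log(|\lambda-z|\vee e^s)-\tfrac1{\sqrt2}\big(|z|^2+e^{2s}+N\log N-N+\tfrac12\big).\tag{2.1}$$
Thus $h(z;s)$ depends only on the points outside the circle. For $s'<s$, the increment $h(z;s')-h(z;s)$ depends only on the points inside it, by a formula not involving $N$.

**Conventions.**

* *Negligible* means $O(N^{-K})$ for every $K$, and *w.o.p.* means outside an event of negligible probability.
* The letter $\delta$ denotes deterministic quantities that are $O(t^{-K})$ for every $K$.
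* We fix $s_0=\log^{5/4}t+o(1)$ with $e^{2s_0}$ an integer, so that $e^{-cs_0}=\delta$.
* A pair $(z,s)$ is *admissible* if $|z|+100e^s\le\sqrt N$.
* The variables $\Gamma_i$ are independent with law Gamma$(i,1)$.

The w.o.p. statements of this section also hold for $\mathrm{Gin}_{N'}$ with $N'\le N$, by the same proofs, with errors still measured in terms of $N$.

**Lemma 2.1.** (a) If $S\subset\overline D(0,\sqrt N)$ has 1-neighbourhood $S_1$, then $\mathbb E\sup_Se^{2\sqrt2h}\le C|S_1|e^{4t}$. Moreover $\sup_{\mathbb C}h\le t^2$ w.o.p.

(b) If $\sup h\le t^2$ and $h(w)>u\ge-t^2$, then $\{h>u-3\}\cap D(w,3t^2)$ has area at least 1.

*Proof.* (a) Let $P$ be the characteristic polynomial of $\mathrm{Gin}_N$. The two-point function of $\mathrm{Gin}_{N+2}$ is
$$\frac{|z-z'|^2e^{-|z|^2-|z'|^2}}{\pi^2N!(N+1)!}\,\mathbb E|P(z)P(z')|^2 .$$
It is at most the two-point function $\pi^{-2}(1-e^{-|z-z'|^2})$ of the infinite ensemble, because the kernels are ordered. Letting $z'\to z$ gives $\mathbb E|P(z)|^4\le N!(N+1)!\,e^{2|z|^2}$. Hence $\mathbb Ee^{2\sqrt2h(z)}\le Ce^{4t}$ for $|z|\le\sqrt N+1$.

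The function $h+|\cdot-z|^2/\sqrt2$ is subharmonic, so $e^{2\sqrt2h(z)}\le C\int_{D(z,1)}e^{2\sqrt2h}$. This proves the first claim. The second follows by the maximum principle outside $D(0,\sqrt N)$.

(b) Starting from $w$, move to a point within distance 1 where $h$ is higher by 1, for as long as this is possible. After at most $2t^2$ steps we reach $w^*$ with $h\le h(w^*)+1$ on $D(w^*,1)$. The mean of $h$ on this disc is at least $h(w^*)-\frac12$. Apply Markov's inequality to $h(w^*)+1-h$. ∎

**Lemma 2.2 (Markov property).** Let $|z|+3\sqrt n\le\sqrt N$. One can couple $\mathrm{Gin}_N$ with independent configurations $\mathcal I\overset d=z+\mathrm{Gin}_n$ and $\mathcal O$ so that, with probability at least $1-CNe^{-cn}$:

* $\mathcal I\subset D(z,2\sqrt n)$ and $\mathcal O\cap D(z,\sqrt n/2)=\emptyset$;
* $\mathrm{Gin}_N$ equals $\mathcal I\cup\mathcal O$, except for the angles about $z$ of the points in the annulus $\mathcal A=\{\sqrt n/2<|\lambda-z|<2\sqrt n\}$.

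If $z=0$, the squared moduli of $\mathcal O$ are distributed as $\{\Gamma_{n+1},\dots,\Gamma_N\}$.

*Proof.* Let $e_i(\lambda)=\lambda^ie^{-|\lambda|^2/2}/\sqrt{\pi i!}$ and $\mathcal H_N=\operatorname{span}(e_i)_{i<N}$. The density of $\mathrm{Gin}_N$ is $|e_0\wedge\dots\wedge e_{N-1}|^2$, where the wedge denotes the normalised Slater determinant.

The translates $u_i(\lambda)=e^{\mathrm i\operatorname{Im}(\lambda\bar z)}e_i(\lambda-z)$ form another orthonormal basis of $\mathcal H_\infty$. Let $v_1,\dots,v_{N-n}$ be an orthonormal basis of the functions in $\mathcal H_N$ vanishing to order $n$ at $z$. Each $v_j$ lies in the closed span of $(u_i)_{i\ge n}$.

The $e_i$ are orthogonal on every centred annulus, and $|\lambda|^2$ has the law of $\Gamma_{i+1}$ under $|e_i|^2$. Gamma tail bounds therefore show, for $i<n$, that
$$\tilde u_i=u_i\mathbf 1_{D(z,2\sqrt n)},\qquad\tilde v_j=v_j\mathbf 1_{D(z,\sqrt n/2)^c}$$
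are within $Ce^{-cn}$ of $u_i$ and $v_j$ in $L^2$. They also show that a unit vector of $\mathcal H_\infty\ominus\mathcal H_N$ has norm at most $e^{-cn}$ on $D(0,\sqrt N-\sqrt n)$. So $u_i$ is within $Ce^{-cn}$ of $\mathcal H_N$.

The norm of a wedge is at most the product of the norms of its factors. Replacing one factor at a time, we find that $|\bigwedge\tilde u_i\wedge\bigwedge\tilde v_j|^2$ is within $CNe^{-cn}$ in $L^1$ of the density of $\mathrm{Gin}_N$.

Let $\phi$ be bounded, and radial about $z$ on $\mathcal A$. Then $\int\phi\,\tilde u_i\overline{\tilde v_j}=0$, since the product is supported in $\mathcal A$ and the two factors have disjoint angular frequencies. The Gram matrix in Andréief's identity is therefore block diagonal, and
$$\int\Big|\bigwedge\tilde u_i\wedge\bigwedge\tilde v_j\Big|^2\prod\phi(\lambda)=\int\Big|\bigwedge\tilde u_i\Big|^2\prod\phi(\lambda)\ \cdot\int\Big|\bigwedge\tilde v_j\Big|^2\prod\phi(\lambda).$$
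These product functionals determine the law of a configuration whose angles in $\mathcal A$ are forgotten. Let $\mathcal O$ have density $|\bigwedge v_j|^2$, remove the truncations, and take a maximal coupling.

For $z=0$ we may take $v_j=e_{n+j-1}$. The Gram matrix is then diagonal for radial $\phi$, which gives the last claim. ∎

**Corollary 2.3.** Let $s\ge s_0$, let $(w,s+1)$ be admissible and let $|w-w'|\ge e^s$. Up to a negligible error in total variation, the configurations in $D(w,e^{s-3})$ and $D(w',e^{s-3})$ are independent. If $|w-w'|\le e^{s+1}$, they are also jointly independent of the configuration outside $D(w,e^{s+4})$.

*Proof.* For the first claim apply Lemma 2.2 at $w$ with $\sqrt n\approx e^{s-2}$. For the second apply it first with $\sqrt n\approx e^{s+3}$. ∎

**Proposition 2.4.** Let $(z,\tau)$ be admissible, let $k=t-\tau$, and let $n=e^{2L}$ be an integer with $s_0\le L\le\tau$. One can couple $\mathrm{Gin}_N$ with three independent objects: a $\sigma$-field $\mathcal F$, a standard Brownian motion $\beta$, and a copy of $\mathrm{Gin}_n$. There is an $\mathcal F$-measurable $B$ such that, w.o.p.:

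1. The points outside $D(z,20e^\tau)$ agree with an $\mathcal F$-measurable configuration. The values $h(z;s)$, $s\ge\tau$, are within $\delta$ of $\mathcal F$-measurable variables.
2. $h(z;s)=B+\beta_{\tau-s}+O(\delta)$ for $L\le s\le\tau$.
3. $\mathrm{Gin}_N=z+\mathrm{Gin}_n$ in $D(z,e^L/2)$, and $h(z;s)=B+\beta_{\tau-L}+h_n(0;s)+O(\delta)$ for $-\infty\le s\le L-1$.

Moreover, for fixed $\gamma>-\sqrt2$ and all real $a$,
$$\mathbb Ee^{\gamma h_n(0)}\asymp e^{\gamma^2L/2},\qquad\mathbb P(B>a)\le Ce^{4k-2\sqrt2a},\qquad\mathbb E\big[(k^{12}+|B|)e^{2B-2k}\big]\le Ce^{0.9k}.\tag{2.2}$$

*Proof.* The proof needs only 30 in place of 100 in the definition of admissibility. Apply Lemma 2.2 at $z$ with $n_1=\lceil e^{2\tau+4}\rceil$. Then apply it with $n$ at the centre of the resulting $\mathrm{Gin}_{n_1}$.

The squared distances to $z$ are now those of $\mathcal O$ together with $\Gamma_1,\dots,\Gamma_{n_1}$, of which the first $n$ belong to $\mathrm{Gin}_n$. For $s\le\tau+1$, the difference $h(z;s)-h_{n_1}(0;s)$ is a function of $\mathcal O$ that does not depend on $s$.

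Put $x_i=(\log\Gamma_i-\mathbb E\log\Gamma_i)/\sqrt2$. Since $\sum_{i\le n}\mathbb E\log\Gamma_i=n\log n-n+\frac12+O(1/n)$, we have $h_n(0)=\sum_{i\le n}x_i+O(1/n)$. The first part of (2.2) follows from $\log\mathbb Ee^{\gamma x_i}=\gamma^2/(4i)+O(i^{-2})$. We claim that, w.o.p.,
$$h_{n_1}(0;s)=\sum_{r<i\le n_1}x_i+O(\delta),\qquad r=e^{2s},\quad s_0\le s\le\tau+1.\tag{2.3}$$

The Gamma densities sum to 1, so $\sum_{i\ge1}\mathbb E\log_+(r/\Gamma_i)=r$. By (2.1), the left side of (2.3) has mean $O(\delta)$. After centring, the two sides differ by the centred sum of the independent terms $\log_+(\Gamma_i/r)/\sqrt2$ for $i\le r$ and $\log_+(r/\Gamma_i)/\sqrt2$ for $i>r$. W.o.p. these terms vanish unless $|i-r|\le2r^{0.6}$, and each is at most $Cr^{-0.4}$. Hoeffding's inequality for the truncated terms bounds the centred sum by $r^{-0.05}$ w.o.p. A union bound over a fine grid of $r$ proves (2.3).

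The Komlós–Major–Tusnády coupling [KMT] gives standard Gaussians $g_i$, with the pairs $(\Gamma_i,g_i)$ independent, such that w.o.p. $|\Gamma_i-i-\sqrt i\,g_i|\le i^{0.2}$ for all $i>n$. Put $x_i'=g_i\big(\frac12\log\frac i{i-1}\big)^{1/2}$. The differences $x_i-x_i'$ are independent, centred, and w.o.p. $O(i^{-0.8})$. By Hoeffding's inequality, all their partial sums beyond $n$ are $O(\delta)$ w.o.p.

The sum $\sum_{m<i\le m'}x_i'$ is a Brownian increment over a time $\frac12\log(m'/m)$. Build $\beta$ from the $x_i'$ with $n<i\le e^{2\tau}$ and independent bridges. Let $\mathcal F$ be generated by $\mathcal O$ and the $\Gamma_i$ with $i>e^{2\tau}$. Statements 1–3 now follow from (2.1) and (2.3).

Finally take $\gamma=2\sqrt2$ and $I=\beta_{\tau-L}+h_n(0)$, so that $h(z)=B+I+O(\delta)$ w.o.p. By independence, and Cauchy–Schwarz on the exceptional event,
$$\mathbb P(B>a)\,\mathbb Ee^{\gamma I}\le2e^{-\gamma a}\,\mathbb Ee^{\gamma h(z)}+\text{negligible}.$$
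Lemma 2.1 gives the second part of (2.2) up to an additive negligible term $\epsilon_N$. We remove this term by truncating $B$ at the level $a$ where $e^{4k-\gamma a}=\epsilon_N$. The third part follows because $2\sqrt2-2<0.9$. ∎

**Lemma 2.5.** W.o.p., for all admissible $(z,s)$ with $s\ge2s_0$ and all $|w-z|\le e^{s-s_0}$,
$$|h(w;s)-h(z;s)|\le\delta\,(1+|h(z;s)|).$$

*Proof.* These circle means are $CN$-Lipschitz in the centre and in $s$, so it suffices to treat fixed $z,w,s$. Put $\epsilon=e^{-s_0/4}$. Let $\sigma$ be a smooth radial probability density on $\{e^{s-\epsilon}<|x|<e^s\}$ with $|\nabla\sigma|\le C\epsilon^{-2}e^{-3s}$. By Proposition 2.4 and the Brownian modulus of continuity, $h*\sigma(z)=h(z;s)+O(\delta)$ w.o.p., and likewise at $w$.

Proposition 2.4 with $L=s_0$ also shows that, w.o.p., $h(z)$ and all $h(z;s')$ with $s_0\le s'\le s+1$ are at least $h(z;s)-t^2$. For $s'<s_0$ we have $h(z;s')\ge h(z)-e^{2s_0}$ by (2.1). These small radii carry a fraction at most $e^{-2s_0}$ of the area of $D(z,2e^s)$.

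Hence the nonnegative function $t^2-h$ has mean at most $Ct^2+|h(z;s)|$ on that disc. Therefore
$$|h*\sigma(w)-h*\sigma(z)|\le C\epsilon^{-2}e^{-s_0}\big(t^2+|h(z;s)|\big).\qquad∎$$

**Squares.** From now on $\ell$ is a power of two with $t^{1/3}\le\ell\le t/2$, and $\square$ is the closed square of side $e^\ell$ centred at 0. Put
$$n=e^{2L}=\lceil e^{2\ell+2\log^{3/2}\ell}\rceil,\qquad g=L-\ell,\qquad Y_\ell=\max_\square h_n-2L.$$
The law of $Y_\ell$ depends only on $\ell$. Note that $g\gg s_0$.

In the coupling of Proposition 2.4 we have $h(z+w)-h(z+w;L-5)=h_n(w)-h_n(w;L-5)$ for $w\in\square$. Applying Lemma 2.5 to both fields gives, w.o.p.,
$$\max_{z+\square}h=B+\beta_{\tau-L}+2L+Y_\ell+O\big(\delta(1+|B|)\big).\tag{2.4}$$
W.o.p. both sides are negative unless $|B|\le3t^2$. So the error is $O(\delta)$ whenever we ask whether the maximum exceeds a positive level.

We use the squares $z+\square$ with centres in the lattice $\Lambda=e^\ell(1+e^{-\log^2\ell})\mathbb Z^2$. The thin strips between them are called *corridors*.

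## 3. High points

Fix a scale $\tau$, admissible for all points considered. Put
$$H(w)=h(w)-h(w;\tau),\qquad H(w;s)=h(w;s)-h(w;\tau),\qquad u=2\tau+y,\qquad\vartheta=\log^{3/2}t,$$
where $|y|\le2t$ and $u\ge0$. Call $w$ *tame* if $H(w;\cdot)$ oscillates by at most $\vartheta$ on every unit subinterval of $[s_0,\tau]$. Apply Proposition 2.4 with inner scale $s_0$. The exponential Markov inequality with exponent 2 and Girsanov's theorem give
$$\mathbb P(H(w)>u)\le Ce^{-2\tau-2y},\qquad\mathbb P(H(w)>u,\ w\text{ not tame})\le e^{-2\tau-2y-c\log^3t}.\tag{3.1}$$
Let $s_0+3\le s\le\tau-4$, $e^s\le|w-w'|\le e^{s+1}$ and $|d|\le t$. Then
$$\mathbb P\big(H(w)>u,\ w\text{ tame},\ h(w')-h(w';s-3)>2s+d\big)\le Ce^{-2\tau-2y}\,e^{-2s-2d+14\vartheta}.\tag{3.2}$$
Indeed, the first two conditions imply $[h(w)-h(w;s-3)]+H(w;s+4)>u-7\vartheta$. By Corollary 2.3, these two summands and $h(w')-h(w';s-3)$ may be treated as independent. The same exponential bound then applies to each.

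Put $b=\log^4\ell$ and fix $s^*\in[L+10,\tau-5]$. Call $z\in\Lambda$ a *candidate* if
$$|h(z;\tau)|\le t^2,\qquad\max_{z+\square}h-h(z;\tau)>u,\qquad H(z;s)\le u-2s-b\ \text{ for }L+1\le s\le s^*.$$

**Lemma 3.1.** The candidates can be divided into regular and irregular ones so that, for each $z$,
$$\mathbb P(z\text{ irregular})+\sum_{0<|z'-z|\le e^{s^*}}\mathbb P(z,z'\text{ both regular})\le e^{2\ell-2\tau-2y-c\log^3t}.$$

*Proof.* By Lemmas 2.1(b) and 2.5, w.o.p. the $3t^2$-neighbourhood of a candidate square contains a set of area 1 on which $H>u-4$. Call the candidate regular if the set $E_z$ of tame points with $H>u-4$ in this neighbourhood has area at least $\frac12$. The first term is then bounded by (3.1) and Markov's inequality.

Let $w\in E_z$. Lemma 2.5 gives $H(w;s)\le u-2s-b+1$ on $[L+1,s^*]$. Since $\vartheta\log^2\ell=o(b)$, tameness gives $H(w;s)\le u-2s-b/2$ down to $s=\ell-\log^2\ell-6$. Hence $h(w)-h(w;s)>2s+b/2-4$ throughout this range.

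Points of $E_z$ and $E_{z'}$ are at distance between $\frac12e^{\ell-\log^2\ell}$ and $2e^{s^*}$. Bound the indicator that both are regular by $4|E_z||E_{z'}|$, and integrate (3.2) over $w$ and $w'$. The sum is at most $Ct\,e^{2\ell-2\tau-2y-b+14\vartheta}$. ∎

## 4. The constant

Define
$$p_\ell(y)=e^{2g+2y}\,\mathbb P(Y_\ell>y),\qquad a_\ell=\int y_+\,p_\ell(y)\,dy,\qquad\nu_\ell=\int p_\ell(y)\,dy.$$

**Proposition 4.1.** We have $p_\ell\le C$, $\nu_\ell\le C\ell^{-1/2}$ and $\int_{2\ell}^\infty yp_\ell\le Ce^{-c\ell}$. Along powers of two, $a_\ell\to c_*\in(0,\infty)$.

*Proof.* Take $N=\lceil e^{8\ell}\rceil$. Primes refer to $\ell'=2\ell$, and $\epsilon_\ell$ denotes any quantity of size $O(e^{-c\log^2\ell})$.

*Step 1: upper bounds.* By (2.3) with $n_1=N$, the circle means at the origin used below are w.o.p. at most $t^2/2$ in absolute value. Hence (2.4) and Lemma 2.5 give, w.o.p.,
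$$Y_\ell+2L=\max_\square H+O(\delta)\qquad\text{when }\tau=L,\tag{4.1}$$
and similarly for $\ell'$. Lemma 2.1(b) and (3.1) then give $p_\ell(y)\le C$ for $|y|\le2\ell$.

Trivially $p_\ell(y)\le e^{2g+2y}$. Lemma 2.1(a) gives $p_\ell(y)\le Ce^{\alpha^2L/2-\alpha y}$ with $\alpha=2\sqrt2-2$. The heat flow for time $T=L'-L$ preserves this bound, with $L'$ in place of $L$. So the range $|y|>2\ell$ contributes $O(e^{-c\ell})$ to every integral below.

*Step 2: a recursion.* For a standard Brownian motion $V$, let
$$K_a\phi(y)=\mathbf E_y\big[\phi(V_T);\ \min\nolimits_{[0,T]}V>a\big].$$
We claim that, for $|y|\le2\ell$,
$$(1-\delta)K_{2b}p_\ell(y+\delta)-\epsilon_\ell\ \le\ p_{\ell'}(y)\ \le\ (1+\delta)K_{-2b}p_\ell(y-\delta)+\epsilon_\ell.\tag{4.2}$$

Use (4.1) for $\ell'$, so that $\tau=L'$. There are $e^{2\ell'-2\ell}(1+O(\delta))$ lattice squares inside $\square'$. For each of them, Proposition 2.4 shows that $u-2(L'-v)-H(z;L'-v)$ is within $\delta$ of $V_v=y-\beta_v+2v$. By (2.4), the square exceeds the level $u$ when $Y_\ell>V_T$, up to $\delta$. Girsanov's theorem gives
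$$\mathbb P\big(Y_\ell>V_T,\ \min V>a\big)=e^{2\ell-2L'-2y}K_ap_\ell(y).$$

For the lower bound, let $\mathcal N$ be the number of regular candidates, with $s^*=\ell'+1$. Use $\mathbb P(\mathcal N\ge1)\ge\mathbb E\mathcal N-\mathbb E\mathcal N(\mathcal N-1)$ and Lemma 3.1.

For the upper bound, take a union bound over the squares, after excluding two events.

* The level may be exceeded outside the squares. By Lemma 2.1(b) and (3.1), this has probability at most $Ce^{-2g'-2y-\log^2\ell}$.
* We may have $H(z;s)>u-2s+b$ for some $z\in\square'$ and $s\in[L,L']$. For $s\in[i,i+1]$, Lemma 2.5 reduces this to a net of $Ce^{2(L'-i)+2s_0}$ points. Each has probability at most $Ce^{-2(L'-i)-2y-2b}$, by Doob's inequality.

After multiplication by $e^{2g'+2y}$, both probabilities are $\epsilon_\ell$. This proves (4.2).

*Step 3: convergence.* The kernel $K_a$ is symmetric, fixes $(y-a)_+$, and satisfies $K_a1(y)\le(y-a)_+/\sqrt T$. Put $\tilde a_\ell=a_\ell+2b\nu_\ell$. Integrating (4.2) gives
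$$(1-\delta)a_\ell-2b\nu_\ell-\epsilon_\ell\le a_{2\ell}\le(1+\delta)\tilde a_\ell+\epsilon_\ell,\qquad\nu_{2\ell}\le C\ell^{-1/2}\tilde a_\ell+\epsilon_\ell.\tag{4.3}$$
So $\tilde a_{2\ell}\le(1+C\ell^{-1/3})\tilde a_\ell+\epsilon_\ell$, and $\tilde a_\ell$ is bounded. Then $\nu_\ell\le C\ell^{-1/2}$, and $a_\ell$ converges to some finite $c_*$.

*Step 4: positivity.* Suppose $c_*=0$, and put $A_m=\sup_{i\ge m}\tilde a_{2^i}$. Writing $a_\ell$ as the sum of its later decrements, (4.3) gives $A_{m+1}\le C2^{-m/3}A_m+Ce^{-cm^2}$. Hence $\nu_\ell\le Ce^{-c\log^2\ell}$. We contradict this by a crude second moment bound.

Take $\tau=L$. Let $S$ be the area of the set of tame $w\in\square$ such that $H(w)>2L-g$ and $H(w;s)\le2(L-s)+1$ on $[s_0,L]$.

With probability at least $ce^{-2(L-s_0)}L^{-3/2}$, the path $\beta_v-2v$ stays below $\frac12$ up to time $L-s_0$ and ends in $[-1,0]$. The independent inner field at scale $s_0$ is at least $-s_0$ at its centre with probability at least $\frac12$. Removing the points that are not tame by (3.1), we get $\mathbb ES\ge e^{-3g}$.

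For the second moment, use (3.1) for pairs at distance at most $e^{s_0+4}$. For the other pairs use (3.2) with $y=-g$ and $d=-g-7$. This gives $\mathbb ES^2\le e^{C\vartheta}$.

Thus $\mathbb P(Y_\ell>-g-1)\ge e^{-C\vartheta}$, and so $\nu_\ell\ge e^{-C\log^{3/2}\ell}$. This is the required contradiction. ∎

## 5. A ballot lemma

Put $b(j)=\log^4j$. Fix a mollifier $\rho=\rho'*\rho''$, where $\rho'$ and $\rho''$ are smooth radial probability densities supported in $\{0.5<|x|<0.6\}$ and $\{|x|<0.1\}$. Let $\varrho$ be the law of $-\log|x|$ under $\rho$. It is supported in $[0,1]$.

For a path $W$, write $V=-W$ and $o_j=\sup_{[j,j+1]}|W-W_j|$. Consider two rules at integer times $j\ge10$:

* the *weak* rule: $\int(W_{j+v}+2v)\,\varrho(dv)\le b(j)$;
* the *strong* rule: $W_j\le-b(j)$ and $o_j\le\log^{3/2}j$.

The strong rule implies the weak one. A path *survives* on $[k,T]$ if the rule holds at all integers in $[k,T-1]$. We use two terminal functions:

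* (a) $\psi(y)=c_*^{-1}t^{3/2}p_\ell(y+x-\frac34\log t)$, where $T=t-L$, $\ell\in[t^{1/3},2t^{1/3})$ and $x$ is bounded;
* (b) $\psi\equiv\sqrt T$.

Under $\mathbf P_{k,v}$, let $V$ be a standard Brownian motion with $V_k=v$.

**Lemma 5.1.** For each rule and each $k\ge10$ there is a function $R_k\ge0$, with $|R_k(v)-v_+|\le Cb(k)$ for $|v|\le k^2$, such that in both cases (a) and (b)
$$\mathbf E_{k,v}\big[\psi(V_T);\ \text{survival on }[k,T]\big]\longrightarrow\sqrt{2/\pi}\,R_k(v)\qquad(T\to\infty),$$
locally uniformly in $v$. The left side is at most $C(k^{12}+|v|)$ for all $k\le T$. Also, for $J\ge2k$,
$$\mathbf P_{k,v}\big(\text{survival on }[k,J]\big)\le C\big(v_++b(J)\big)/\sqrt J.\tag{5.1}$$

*Proof.* Both rules have the following two properties.

* If the rule holds at $j$, then $V\ge-b(j)-2o_j$ on $[j,j+1]$.
* If it fails at $j$, then $V_j\le b(j)$ or $o_j>\log^{3/2}j$.

So survival up to $J$ forces $\min V\ge-3b(J)$, unless some $o_j$ exceeds $b(J)$. The reflection principle gives (5.1).

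Let $\zeta$ be the first time $j+1$ such that the rule fails at $j$. Then $|V_\zeta|\le v_-+4b(\zeta)$, unless $o_j>\log^{3/2}j$ for $j=\zeta-1$ or $j=\zeta-2$. That exception contributes at most $C\sum_{j\ge k}(|v|+\sqrt j)e^{-c\log^3j}$ to $\mathbf E|V_\zeta|$. Summing (5.1) over dyadic $J$ gives $\mathbf E|V_\zeta|\le C(k+|v|)$ in general, and $\mathbf E|V_\zeta|\le v_-+Cb(k)$ for $|v|\le k^2$.

By optional stopping,
$$\mathbf E[V_J;\zeta>J]\longrightarrow R_k(v):=v-\mathbf EV_\zeta,$$
locally uniformly in $v$. By (5.1), $\mathbf E[(V_J)_-;\zeta>J]\to0$, so $R_k\ge0$. The bound on $R_k-v_+$ follows.

If $k\ge T^{1/8}$, the upper bound follows from $\psi\le CT^{3/2}$. Otherwise put $J=\lfloor\sqrt T\rfloor$ and $d=4b(T)$. Outside an event of probability $O(T^{-2})$, survival on $[J,T]$ is implied by $\min_{[J,T]}V>d$ and implies $\min_{[J,T]}V>-d$.

Consider Brownian motion started at $y_0>0$ and killed at 0, run for time $T'=T-J$. Its density at $y$ is at most $\sqrt{2/\pi}\,y_0y\,T'^{-3/2}$. Its survival probability is at most $\sqrt{2/\pi}\,y_0T'^{-1/2}$. Both bounds are asymptotically sharp for $y_0,y=O(T^{1/3})$. In case (a), Proposition 4.1 gives
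$$t^{-3/2}\int(y\pm d)_+\psi(y)\,dy=c_*^{-1}a_\ell+O(d\,\nu_\ell)\longrightarrow1,$$
and only $y=O(T^{1/3})$ contributes in the limit.

In both cases, therefore, the expectation lies between the two quantities $(\sqrt{2/\pi}+o(1))\,\mathbf E[(V_J\mp d)_+;\zeta>J]+o(1)$. For the lower bound we use that $V_J\le T^{1/3}$ with overwhelming probability when $v$ is bounded. Finally, $d\,\mathbf P(\zeta>J)=o(1+|v|)$ by (5.1). ∎

## 6. The Ginibre extremal process

Take $\ell\in[t^{1/3},2t^{1/3})$ and put
$$\Pi_N=\sum_{z\in\Lambda}\delta_{(z/\sqrt N,\ \max_{z+\square}h-m_t)},\qquad W_v(z)=h(z;t-v)-2v.$$
We call $v$ the *depth*. The weak rule at depth $j$ says $h*\rho_{e^{t-j}}(z)\le2j+b(j)$. We compare two weights:
$$\text{(a)}\quad\omega(z)=c_*^{-1}e^{2x}Ne^{-2\ell}\,\mathbf 1\big\{\max\nolimits_{z+\square}h>m_t+x\big\},\qquad T=t-L;$$
$$\text{(b)}\quad\omega(z)=N\wedge\sqrt T\exp\big(2h*\rho_{e^{t-T}}(z)-2\operatorname{Var}(X_0*\rho_{e^{-T}})\big),\qquad T\text{ a fixed integer}.$$
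"In the limit" means $N\to\infty$ in case (a), and $N\to\infty$ followed by $T\to\infty$ in case (b).

**Step 1: the one-point formula.** Apply Proposition 2.4 at an admissible depth $k$. Define $\hat W_v=B+\beta_{v-k}-2v$. Define $\hat\omega$ from $\hat W$ and $Y_\ell$ by dropping all errors, and the cap in (b).

By the definition of $p_\ell$, the conditional mean of $\hat\omega$ given the path up to depth $T$ is $e^{2\hat W_T+2T}\psi(-\hat W_T)$ in case (a). The same holds in case (b), because $\operatorname{Var}(X_0*\rho_{e^{-T}})=T+\operatorname{Var}\int\beta\,d\varrho$. Girsanov's theorem gives
$$\mathbb E\big[\hat\omega;\ \hat W\text{ survives on }[k,T]\ \big|\ \mathcal F\big]=e^{2\hat W_k+2k}\,\mathbf E_{k,-\hat W_k}\big[\psi(V_T);\ \text{survival}\big].\tag{6.1}$$

Negligible events do not matter, since $\omega\le CN$. In upper bounds, the errors $\delta$ are absorbed by shifting $x$ and the starting point by a constant.

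In asymptotic identities with $k$ fixed, these errors cost $o(1)$. To see this, start the coupling one unit of depth earlier. Each of the $O(T)$ quantities tested by the rules then has a bounded density under $\mathbf P$. One of them lies within $\delta$ of its threshold with probability $O(T\delta)$, while $\psi\le CT^{3/2}$.

**Step 2: the weak rule, the corridors and the edge.** Let $S'$ be the $e^{t-k}$-neighbourhood of a set $S$, and suppose depth $k$ is admissible on $S'$. For $k\le j\le T$, Jensen's inequality gives
$$\sup_Se^{2h*\rho_{e^{t-j}}}\le Ce^{-2(t-j)}\int_{S'}e^{2h*\rho'_{e^{t-j}}}.$$
Restrict to the event $\sup h\le10t$. The integrand then has mean at most $Ce^{0.9k+2j}$, by Proposition 2.4. Hence
$$\mathbb P(\text{the weak rule fails at depth }j\text{ somewhere in }S)\le Ce^{0.9k}\frac{|S'|}Ne^{-2b(j)}+N^{-1}.\tag{6.2}$$

For $i\le t/2$, consider the annulus $S_i=\{e^{-i}\le1-|z|/\sqrt N\le e^{1-i}\}$. It has area $O(Ne^{-i})$, and we may take $k=i+10$. By Proposition 2.4,
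$$\mathbb P(h(w)>2t+y)\le Ce^{0.9i-2t-2y}\qquad\text{for }w\text{ near }S_i,\ |y|\le2t.$$
By Lemma 2.1(a), the remaining strip next to the circle exceeds $2t+y$ with probability at most $Ce^{(5.5-4\sqrt2)t-2\sqrt2y}$. Note that $5.5<4\sqrt2$. There are three consequences.

First, Lemma 2.1(b) for $y\le t$ and Lemma 2.1(a) for $y\ge t$ give
$$\mathbb P(\max h>2t+y)\le Ce^{-2y}\qquad(y\ge0).\tag{6.3}$$

Second, the corridors in the annuli reach the level $m_t+x$ with probability $O(t^{3/2}e^{-\log^2\ell})=o(1)$.

Third, (6.1), Lemma 5.1 and (2.2) show that the expected number of squares centred in $S_i$ that exceed $m_t+x$ and survive the weak rule is $O(e^{-i/10})$. Together with (6.2), this gives
$$\limsup_N\ \mathbb P\big(h(z)>m_t+x\text{ for some }z\text{ with }1-e^{-i}\le|z|/\sqrt N\le1\big)\le C_xe^{-i/10}.\tag{6.4}$$

**Step 3: good points carry the mass.** Fix $0\le\varphi\in C_c(\mathbb D)$ and put
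$$\Theta=\frac{e^{2\ell}}N\sum_{z\in\Lambda}\varphi(z/\sqrt N)\,\omega(z).$$
Call $z$ *good* if $|W_{k_0}|\le k_0^2$ and its path survives the strong rule on $[k_0,T]$. Let $\Theta^{k_0}$ be the sum over good $z$. We claim that $\Theta-\Theta^{k_0}\to0$ in probability, in the limit followed by $k_0\to\infty$.

By (6.2), with probability $1-o_{k_1}(1)$ all relevant paths survive the weak rule from depth $k_1$ onwards. Fix $k_1$. Apply (6.1) at depth $k_1$, the Markov property at time $k_0$, and Lemma 5.1.

The functions $R_{k_0}$ of the two rules differ by at most $Cb(k_0)$ on $[-k_0^2,k_0^2]$. Values outside this interval contribute $O(e^{-ck_0})$, by (2.2) and Gaussian tails. By (5.1), the limiting expected weight of points that survive the weak rule but are not good is at most $C(k_1)\,b(k_0)^2k_0^{-1/2}$. This proves the claim.

**Step 4: second moments.** Constants may now depend on $k_0$. For a good $z$, Lemma 2.5 shows that w.o.p.
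$$\max_{z+\square}h=\max_{w\in z+\square}\big[h(w)-h(w;L-5)\big]+h(z;L-5)+O(\delta).$$
Use the right side to evaluate $\omega$ in case (a). In both cases, the weight and the path after depth $k$ are then determined by $W_k$ and the points in $D(z,e^{t-k})$.

For an integer $a$, let $I(z,k,a)$ be the weight computed with $W_k=a+1$, multiplied by the indicator of weak survival on $[k,T]$ computed with $W_k=a-1$. It depends only on the points in $D(z,e^{t-k})$. It dominates $\omega(z)$ w.o.p. when $z$ is good and $W_k\in(a-1,a]$. By Step 1 and Lemma 5.1, up to a negligible error,
$$\mathbb EI(z,k,a)\le C(k^{12}+|a|)\,e^{2a+2k}.$$

Let $e^{t-j}\le|z-z'|\le e^{t-j+1}$ with $k_0+4\le j\le T-9$. If both points are good, then
$$W_{j+3}(z)\le W_{j-4}(z)+7\log^{3/2}(j+2),\qquad W_{j+3}(z')\le-b(j),$$
and all these values are $O(j^2)$. By Corollary 2.3, the variables $W_{j-4}(z)$, $I(z,j+3,\cdot)$ and $I(z',j+3,\cdot)$ may be treated as independent. Also $\mathbb P(W_{j-4}(z)>a)\le Ce^{-2a-2j}$, up to a negligible error. Summing over the integer parts of the three values gives
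$$\mathbb E[\omega(z)\omega(z');\text{ both good}]\le Ce^{2j-b(j)}.$$
These pairs therefore contribute at most $Ce^{-b(j)}$ to $\mathbb E(\Theta^{k_0})^2$.

More distant pairs contribute $O(1)$, by the independence of the two variables $I(\cdot,k_0+7,\cdot)$.

It remains to treat pairs with $j>T-9$.

* In case (b), a good point has $W_T\le-b(T)/2$. Hence $\mathbb E[\omega^2;\text{good}]\le CTe^{2T-b(T)}$, and these pairs contribute at most $CTe^{-b(T)}$.
* In case (a), a good $z$ with $\omega(z)>0$ is a candidate for $\tau=t-k_0$, $y=-\log t$ and $s^*=L+10$. By Lemma 3.1, the expected numbers of irregular candidates and of close regular pairs tend to 0. The diagonal $z=z'$ contributes $O(\mathbb E\Theta^{k_0})=O(1)$.

So $\Theta^{k_0}$ is uniformly integrable in the limit, in both cases. With Step 3 we also conclude that $\Pi_N$ is tight. Moreover, the probability of two squares above $m_t+x$ within distance $r\sqrt N$, over a compact subset of $\mathbb D$, vanishes as $N\to\infty$ and then $r\to0$.

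Let $(X_0,\Pi)$ be a subsequential limit of $(h(\sqrt N\,\cdot),\Pi_N)$. By the last statement, the atoms of $\Pi$ are simple and have distinct spatial positions.

**Step 5: the conditional intensity.** Let $\mathcal U\subset\mathbb D$ be open and at positive distance from $\operatorname{supp}\varphi$. Let $F\in[0,1]$ be a Lipschitz function of finitely many variables $\langle h(\sqrt N\,\cdot),\varphi_i\rangle$ and $\Pi_N(g_i)$. Here $\varphi_i\in C_c^\infty(\mathbb D)$, and the $g_i$ are Lipschitz with compact support in $\mathcal U\times(-\infty,\infty]$.

In macroscopic coordinates, $F$ is determined by the centred linear statistics of the functions $\phi=\varphi_i*\log|\cdot|$ and $\phi=\log|w-\cdot|$ for $w\in\mathcal U$. These functions are uniformly smooth near $\operatorname{supp}\varphi$.

Fix a large $k>k_0$. For $z\in\operatorname{supp}\varphi$, let $\chi_z$ be a rescaled bump function equal to 1 on $D(z,20e^{-k})$ and supported in $D(z,30e^{-k})$. Define $F_z$ by replacing each $\phi$ with $\phi-\chi_z(\phi-\phi(z))$. The new functions are constant on $D(z,20e^{-k})$. Hence $F_z$ agrees w.o.p. with an $\mathcal F$-measurable variable in the coupling at depth $k$.

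This replacement changes each statistic by
$$\tfrac1{2\pi}\big\langle h(\sqrt N\,\cdot),\ \Delta[\chi_z(\phi-\phi(z))]\big\rangle .$$
The test function here has the form $e^k\zeta(e^k(\cdot-z))$, with $\zeta$ in a bounded subset of $C_c^\infty$. By (I1), the supremum of these pairings over $z$ and $\zeta$ converges in law to the same supremum for $X_0$. The latter is almost surely $O(e^{-k/2})$, because $X_0$ belongs to the Hölder space $C^{-1/2}_{\rm loc}$. Thus $\sup_z|F-F_z|\to0$ in probability as $N\to\infty$ and then $k\to\infty$.

By uniform integrability, (6.1) and Lemma 5.1, in the limit $\mathbb E[\Theta^{k_0}F]$ differs by $o_k(1)$ from
$$\sqrt{\frac2\pi}\,\frac{e^{2\ell}}N\sum_{z\in\Lambda}\varphi(z/\sqrt N)\,\mathbb E\big[F_{z/\sqrt N}\,e^{2\hat W_k+2k}R_k(-\hat W_k);\ z\text{ good up to depth }k\big],$$
where $R_k$ refers to the strong rule. This expression is the same in cases (a) and (b).

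Pass to subsequences along which all the $\Theta^{k_0}$ converge jointly with $(X_0,\Pi)$, to integrable limits $\theta_a^{k_0}$ and $\theta_b^{k_0}$. Then $\mathbb E[\theta_a^{k_0}F]=\mathbb E[\theta_b^{k_0}F]$. This identity extends to every $F\ge0$ that is measurable with respect to $\mathcal G=\sigma(X_0,\Pi|_{\mathcal U})$.

Outside a countable set of $x$, the unrestricted sums $\Theta$ converge to $c_*^{-1}e^{2x}\Pi(\varphi\otimes\mathbf 1_{(x,\infty]})$ in case (a). In case (b) they converge to $M_0(\varphi)$, by (I1) and (I2). These limits dominate $\theta_a^{k_0}$ and $\theta_b^{k_0}$, which converge to them in probability by Step 3. Fatou's lemma, applied once in each direction, gives
$$\mathbb E\big[\Pi(\varphi\otimes\mathbf 1_{(x,\infty]})\ \big|\ \mathcal G\big]=c_*e^{-2x}M_0(\varphi).\tag{6.5}$$

**Step 6: conclusion.** Let $\mu=c_*M_0(dz)\,2e^{-2x}dx$. Successive conditioning in (6.5) gives
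$$\mathbb E\Big[\prod_i\Pi(E_i)\ \Big|\ X_0\Big]=\prod_i\mu(E_i)$$
for compact sets $E_i$ with disjoint spatial projections. The atoms of $\Pi$ have distinct positions, and $M_0$ is non-atomic. So the conditional factorial moment measures of $\Pi$ are the powers $\mu^{\otimes m}$. These determine the law, and $\Pi$ is conditionally Poisson with intensity $\mu$.

With high probability the corridors contain no high points and the high squares are macroscopically separated. The high local maxima then correspond bijectively to the high squares. This proves Theorem 2, with $C_*=2^{3/2}e^{1/\sqrt2}c_*$ after the change of normalisation.

Estimate (6.4) shows that $M_0(\mathbb D)<\infty$ almost surely. It also extends the convergence of maxima to the closed disc. This proves Theorem 1 for Ginibre, jointly with the field. ∎

## 7. Comparison with only two matching moments

We use Lindeberg replacement as in [TV]. The gain from unmatched indices is in the spirit of [SX]. The fact that a few rows can be replaced under two-moment matching is also used in [H]. Here we combine such a replacement with unitary invariance.

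Let $\mu_\theta$ be the mixture that gives weight $\theta$ to the law of $\xi$ and weight $1-\theta$ to the standard complex Gaussian. An *ensemble* is a matrix $A=(x_{ab})$ with independent entries, where each $\sqrt Nx_{ab}$ has one of the laws $\mu_\theta$. We write $\mathbb E_\theta$ when all entries have the law $\mu_\theta$. Let $\partial_{ab}$ and $\bar\partial_{ab}$ be the Wirtinger derivatives.

A smooth real function $F$ is *controlled* if it is invariant under unitary conjugation and its entry derivatives of orders 0 to 12 satisfy two bounds:

* they are at most $N^C(1+\|A\|)^C$ everywhere;
* for every ensemble, w.o.p. they are $O(N^{1/100})$ at all matrices that differ from $A$ by at most $N^{-2/5}$ in at most four entries.

Write $O^+(r)=O(N^{1/100}r)$, and define
$$\mathcal T=\operatorname{Tr}(AA^*)^2-\tfrac2N(\operatorname{Tr}AA^*)^2,\qquad\mathcal SF(A)=\tfrac d{ds}F(e^{s/N}A)\big|_{s=0}.$$

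**Proposition 7.1.** For controlled $F$, uniformly in $\theta\in[0,1]$,
$$\frac d{d\theta}\mathbb E_\theta F=\frac\kappa8\,\mathbb E_\theta[\mathcal S^2F]+\frac\kappa2\,\mathbb E_\theta[(\mathcal T-\kappa\theta)F]+O^+(N^{-1/2}).$$
Moreover, $\mathcal T$ is bounded in $L^2$.

*Proof.* Let $D$ be a product of at most seven entry derivatives. By Taylor expansion, changing the law of one entry changes $\mathbb E\,DF$ by
$$\sum_{i+j\in\{3,4\}}\frac{c_{ij}}{i!\,j!}N^{-(i+j)/2}\,\mathbb E\big[\partial_{ab}^i\bar\partial_{ab}^jDF\big]+O^+(N^{-5/2}).\tag{7.1}$$
Here $c_{ij}$ is the difference of the corresponding mixed moments. In particular, making a bounded number of rows and columns Gaussian costs $O^+(N^{-1/2})$.

*Unbalanced terms.* Call an index $a$ *unbalanced* for $D$ if $DF$ acquires a nontrivial phase when $A$ is conjugated by a phase in coordinate $a$. If row and column $a$ are Gaussian, this conjugation preserves the law of $A$, so $\mathbb E\,DF=0$. Hence $\mathbb E\,DF=O^+(N^{-1/2})$ for every ensemble.

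This bound improves when $D$ has order three. Make row and column $a$ Gaussian one entry at a time. Consider an entry $(a,c)$ or $(c,a)$ for which $c$ does not appear in $D$. In each third-order term of (7.1), the index $c$ is unbalanced. So each such replacement costs only $O^+(N^{-2})$, and therefore $\mathbb E\,DF=O^+(N^{-1})$.

The derivative $\frac d{d\theta}\mathbb E_\theta F$ is the sum of (7.1) over all entries, with $D=1$. The diagonal entries, the third-order terms and the unbalanced fourth-order terms each contribute $O^+(N^{-1/2})$. By permutation symmetry,
$$\frac d{d\theta}\mathbb E_\theta F=\frac\kappa4\,\mathbb E_\theta\big[\partial_{13}^2\bar\partial_{13}^2F\big]+O^+(N^{-1/2}).\tag{7.2}$$

*The balanced term.* Make rows and columns $1,\dots,4$ Gaussian. For $Q$ supported on the block $\{1,2\}\times\{3,4\}$, the function $Q\mapsto\mathbb EF(A+Q)$ is now invariant under $Q\mapsto U_1QU_2^*$ for all $U_1,U_2\in U(2)$. Its quartic Taylor term therefore has the form
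$$\alpha(\operatorname{Tr}QQ^*)^2+\alpha'\operatorname{Tr}(QQ^*)^2 .$$
Put $D_1=\partial_{13}\bar\partial_{13}\partial_{24}\bar\partial_{24}$ and $D_2=\partial_{13}\bar\partial_{23}\partial_{24}\bar\partial_{14}$. On this polynomial, the operators $\partial_{13}^2\bar\partial_{13}^2$, $D_1$ and $D_2$ give $4(\alpha+\alpha')$, $2\alpha$ and $2\alpha'$. Undoing the replacement, we obtain
$$\mathbb E_\theta\big[\partial_{13}^2\bar\partial_{13}^2F\big]=2\,\mathbb E_\theta D_1F+2\,\mathbb E_\theta D_2F+O^+(N^{-1/2}).\tag{7.3}$$

*Integration by parts.* Let $e_1,\dots,e_r$ be distinct entries, with $r\le4$, and let $\Phi$ be a derivative of $F$ of order at most two. Then
$$N^r\,\mathbb E[\bar x_{e_1}\cdots\bar x_{e_r}\Phi]=\mathbb E[\partial_{e_1}\cdots\partial_{e_r}\Phi]+O^+(N^{-1/2}),\tag{7.4}$$
and any pair $(\bar x_e,\partial_e)$ may be replaced by $(x_e,\bar\partial_e)$. Indeed, the entries are centred, so $\Phi$ may be replaced on the left by its mixed difference in these $r$ entries. That difference is $\prod_e(x_e\partial_e+\bar x_e\bar\partial_e)\Phi$, with the derivatives evaluated at $x_{e_1}=\dots=x_{e_r}=0$, up to terms of degree $r+1$.

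Since $\mathcal S=N^{-1}\sum_e(x_e\partial_e+\bar x_e\bar\partial_e)$, formula (7.4) gives $\mathbb E_\theta\mathcal S^2F=4\,\mathbb E_\theta D_1F+O^+(N^{-1/2})$. Pairs of entries that share an index are absorbed in the error.

Formula (7.4) also gives $\mathbb E_\theta D_2F=\mathbb E_\theta[\mathcal CF]+O^+(N^{-1/2})$, where
$$\mathcal C=\sum_{a,b,c,d\text{ distinct}}\bar x_{ab}x_{cb}\bar x_{cd}x_{ad}.$$
By orthogonality, $\mathcal C$ is bounded in $L^2$. Enlarging the sum to all indices with $a\ne c$ and $b\ne d$ changes it by $O(N^{-1/2})$ in $L^2$.

Let $r_a$ and $r_a'$ be the squared norms of the rows and columns, and let $\bar r=N^{-1}\operatorname{Tr}AA^*$. The enlarged sum equals
$$\mathcal T-\sum_a(r_a-\bar r)^2-\sum_a(r'_a-\bar r)^2+\sum_{a,b}|x_{ab}|^4 .$$
Up to $O(N^{-1/2})$ in $L^2$, this is $\mathcal T-2(1+\kappa\theta)+(2+\kappa\theta)=\mathcal T-\kappa\theta$. Combining with (7.2) and (7.3) completes the proof. ∎

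## 8. Proof of Theorem 1

By uniform approximation we may assume that $f$ is Lipschitz. Put $\epsilon=10^{-4}$ and $\eta=N^{-1-\epsilon}$. Define
$$\Psi^\eta(z;A)=\tfrac12\log\det\big((A-z)(A-z)^*+\eta^2\big)-NU(z),\qquad\mathcal M^\eta_f(A)=\max_{\overline{\mathbb D}}(\Psi^\eta-f)-m_N,$$
and write $\mathcal M_f=\mathcal M_f^0$.

**Step 1: dilations.** For bounded $s$ and every matrix $A$,
$$\mathcal M_f(e^{s/N}A)=\mathcal M_{f-sq}(A)+O(N^{-1/2}).\tag{8.1}$$
Indeed, $\Psi(z;e^{s/N}A)=\Psi(e^{-s/N}z;A)+sq(z)+O(1/N)$. Near any point $z_0$, the function $e^\Psi$ is the modulus of a holomorphic function times $e^{O(N|z-z_0|^2)}$. Cauchy's estimate shows that $e^\Psi$ has Lipschitz constant at most $C\sqrt N\sup e^\Psi$. The supremum is attained in $\overline{\mathbb D}$, so (8.1) follows.

**Step 2: regularisation.** For a Ginibre matrix $A$, and for each fixed dilation $e^{s/N}A$, we claim that
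$$\mathcal M_f^{2\eta}-\mathcal M_f\to0\quad\text{in probability}.\tag{8.2}$$

We use the minor expansion of [FPZ], as in [CFG]. Let $b_j$ be the sum of the squared moduli of the minors of $A-z$ of size $N-j$. Let $G$ be an independent matrix of standard complex Gaussians. Then
$$\det\big((A-z)(A-z)^*+4\eta^2\big)=\sum_j(2\eta)^{2j}b_j\le\sum_jj!\,(2\eta)^{2j}b_j=\mathbb E_G|\det(A+2\eta G-z)|^2.$$
The matrix $A+2\eta G$ has the law of $e^{s'/N}A$ with $s'=O(N^{-2\epsilon})$. By (8.1),
$$\mathbb Ee^{2\mathcal M_f^{2\eta}}\le(1+CN^{-2\epsilon})\,\mathbb Ee^{2\mathcal M_f}.$$
The last expectation is at most a power of $\log N$, by (6.3). Since $\mathcal M_f^{2\eta}\ge\mathcal M_f$ and $\mathcal M_f$ is tight, (8.2) follows.

We also need a deterministic fact, valid for every matrix:
$$\mathcal M_f^{2\eta}-\mathcal M_f^\eta\le\tfrac12\log2\quad\Longrightarrow\quad0\le\mathcal M_f^\eta-\mathcal M_f\le\mathcal M_f^{2\eta}-\mathcal M_f^\eta.\tag{8.3}$$
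Take a maximiser $z$ of $\Psi^\eta-f$. Let $\sigma_i$ be the singular values of $A-z$, and put $y_i=\eta^2/(\sigma_i^2+\eta^2)$. At this point
$$\Psi^{2\eta}-\Psi^\eta=\tfrac12\sum_i\log(1+3y_i),\qquad\Psi^\eta-\Psi=-\tfrac12\sum_i\log(1-y_i).$$
The hypothesis forces $y_i\le\frac13$ for all $i$. In that range $-\log(1-y)\le\log(1+3y)$, which proves (8.3).

**Step 3: interpolation.** Replace the maxima in $\mathcal M_f^\eta$ and $\mathcal M_f^{2\eta}$ by the soft maxima $N^{-\epsilon}\log\sum_ze^{N^\epsilon(\cdot)}$ over a grid of mesh $N^{-4}$. This changes them by $o(1)$, deterministically. Let $\Phi$ be a bounded smooth function of these two soft maxima, with bounded derivatives. Put
$$P_v\Phi(A)=\mathbb E_s\Phi(e^{s/N}A),\qquad s\sim\mathcal N(0,v).$$
Then $\partial_vP_v\Phi=\frac12\mathcal S^2P_v\Phi$. For $\chi\in C_c^\infty(\mathbb R)$, define
$$F_\theta=\chi(\mathcal T)\,e^{\kappa(1-\theta)\mathcal T/2-\kappa^2(1-\theta^2)/4}\,P_{1+\kappa(1-\theta)/4}\Phi.$$
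The variance here is at least $\frac34$, because $\kappa\ge-1$.

We check that $F_\theta$ is controlled. An entry derivative of $\Psi^\eta$ of order $r$ is a bounded sum of products of $r$ resolvent entries. The bound (I3) is stable under the permitted changes of four entries, by the resolvent expansion. So the derivatives of order $r$ of the soft maxima are $O(N^{4r\epsilon})$ w.o.p., uniformly over $|s|\le\log N$. Larger $|s|$ contribute negligibly. The derivatives of $\mathcal T$ are $O(1+\|A\|^3)$, and $\|A\|\le N^\epsilon$ w.o.p. The deterministic bounds follow from $\|G(z,\eta)\|\le1/\eta$.

Since $\mathcal S\mathcal T=4\mathcal T/N$, the operator $\mathcal S^2$ passes through the factors depending on $\mathcal T$, with error $o(1)$. The explicit derivative $\partial_\theta F_\theta$ therefore cancels the two terms of Proposition 7.1. So $\frac d{d\theta}\mathbb E_\theta F_\theta=o(1)$, and
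$$\mathbb E_1\big[\chi(\mathcal T)\,P_1\Phi\big]=\mathbb E_0\big[\chi(\mathcal T)\,e^{\kappa\mathcal T/2-\kappa^2/4}\,P_{1+\kappa/4}\Phi\big]+o(1).\tag{8.4}$$

First take $\Phi$ to be a function of the difference of the two soft maxima. By (8.2) and the tightness of $\mathcal T$, we get $\mathcal M_f^{2\eta}-\mathcal M_f^\eta\to0$ in probability for the randomly dilated matrix $e^{s/N}A_N$. By (8.3), the regularisation can then be removed on both sides. Thus (8.4) holds for $\Phi=\phi(\mathcal M_f)$, for any bounded smooth $\phi$ with bounded derivatives.

**Step 4: the tilt.** Write the Ginibre matrix in Schur form $\operatorname{diag}(\lambda)+R$. The strictly upper triangular part $R$ has i.i.d. Gaussian entries and is independent of the spectrum, for any rule of ordering the eigenvalues. By the circular law, we can order them so that $N^{-1}\sum_a|\lambda_a-\lambda_a^0|^2\to0$ in probability, for a bounded deterministic array $\lambda^0$.

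Since $\operatorname{Tr}AA^*-N$ is tight, expanding the traces gives
$$\mathcal T=\sum_a(1-|\lambda_a|^2)^2+2\sum_a|\lambda_a|^2\zeta_a+4\operatorname{Re}\sum_a\bar\lambda_a\zeta'_a+(\text{a function of }R)+o_{\mathbb P}(1),$$
where $\zeta_a=(RR^*+R^*R)_{aa}-1$ and $\zeta'_a=(RR^*R)_{aa}$. For deterministic coefficients,
$$\mathbb E\Big|\sum_a\alpha_a\zeta_a\Big|^2+\mathbb E\Big|\sum_a\alpha_a\zeta_a'\Big|^2\le\frac CN\sum_a|\alpha_a|^2 .$$
So $\lambda$ may be replaced by $\lambda^0$ in the second and third sums. Hence $\mathcal T=\mathcal L_N+\mathcal R_N+o_{\mathbb P}(1)$. Here $\mathcal L_N$ is the centred linear statistic of $(1-|z|^2)^2$, and $\mathcal R_N$ is tight and independent of the spectrum.

Approximate $q^2$ in $H_0^1(\mathbb D)$ by smooth compactly supported functions. By (I1), $\mathcal L_N$ converges, jointly with the field, to a linear functional $\mathcal L$ of $X_0$ satisfying $\operatorname{Cov}(X_0(z),\mathcal L)=-q(z)^2/\sqrt2$.

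Pass to a subsequence along which $\mathcal R_N$ converges in law. In (8.4), let $N\to\infty$ and then $\chi\uparrow1$. The limit of $\mathcal R_N$ contributes only a constant factor, and the choice $\phi=1$ shows that the total weight is 1. So the right side becomes an expectation for the Ginibre limit, tilted by $e^{\kappa\mathcal L/2}/\mathbb Ee^{\kappa\mathcal L/2}$.

This tilt does not change the conditional law of the extremal process given $X_0$. By the Cameron–Martin theorem, it shifts $X_0$ by $-\kappa q^2/(2\sqrt2)$, which multiplies $M_0$ by $e^{-\kappa q^2/\sqrt2}$. The limiting law of the maximum is continuous, so $\phi$ may be replaced by an indicator. Let $s\sim\mathcal N(0,1)$ and $s'\sim\mathcal N(0,1+\kappa/4)$ be independent of everything else. Using (8.1), we obtain
$$\mathbb P\big(\mathcal M_{f-sq}(A_N)\le0\big)\longrightarrow\mathbb E\exp\Big(-C_*\int e^{-2\sqrt2f}\,e^{2\sqrt2s'q-\kappa q^2/\sqrt2}\,dM_0\Big).\tag{8.5}$$

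**Step 5: removing the dilation.** The fields $X_0+\sqrt2s'q$ and $X_\kappa+\sqrt2sq$ have the same law. Comparing their critical chaos measures gives
$$e^{2\sqrt2s'q}M_0\ \overset d=\ e^{2\sqrt2sq+\kappa q^2}M_\kappa .$$
In particular $0<Z_\kappa<\infty$ almost surely.

Let $J(f)$ denote the limit claimed in Theorem 1. For real $r$, put $u_N(r)=\mathbb P(\mathcal M_{f-rq}(A_N)\le0)$. Applying (8.5) to $f-rq$ gives
$$\mathbb E_s\,u_N(r+s)\longrightarrow\mathbb E_s\,J\big(f-(r+s)q\big)\qquad\text{for every }r.$$
The functions $u_N$ are bounded and nonincreasing, so they have pointwise subsequential limits. Gaussian convolution is injective on bounded functions. Hence every such limit equals $r\mapsto J(f-rq)$ almost everywhere. That function is continuous, so by monotonicity the equality holds everywhere. Taking $r=0$ proves Theorem 1. ∎
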